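\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}

\title{The optimal number of symmetrizations of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many symmetrizations are needed to round a convex body of $\R^d$ when $d$ is large. We prove that $2d$ Minkowski symmetrizations bring any body within a factor $1+o(1)$ of a ball, and that $(2-\eps)d$ do not suffice. If a bounded factor is tolerated, $(1+\eps)d$ symmetrizations are enough, for Minkowski as well as for Steiner, and the constant $1$ is optimal. This gives the best leading constants in Klartag's $5d$ theorem and in the $(2+\eps)d$ theorem of Klartag and Milman.
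\end{abstract}

\section{Introduction}

A convex body $A$ of $\R^d$ can be made symmetric about a hyperplane $u^\perp$ in two classical ways. Centering on $u^\perp$ every chord parallel to $u$ produces the \textit{Steiner symmetral} $S_uA$, which has the volume of $A$. Averaging $A$ with its mirror image produces the \textit{Minkowski symmetral} $B_uA$, which has the mean width of $A$. Repeated in suitable directions, either operation drives $A$ to a ball. The question addressed here is how many steps this takes, as a function of $d$.

Much of the literature keeps the dimension fixed. Mani-Levitska \cite{ML} proved that uniform random Steiner symmetrizations converge almost surely. Coupier and Davydov \cite{CD}, building on Klartag \cite{K04}, obtained almost sure rates for both operations. Recently, Ulivelli \cite{U} showed that every sequence of Steiner symmetrals of a convex body converges in shape.

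In high dimension, Bourgain, Lindenstrauss and Milman \cite{BLM1,BLM2} showed that $O(d\log d)$ steps bring any body within a bounded factor of a ball. For independent uniform Minkowski symmetrizations this order is sharp \cite{K00}, but better choices remove the logarithm. Klartag \cite{K02} proved that $5d$ Minkowski symmetrizations reach a ball up to a factor $1+O(\log\log d/\sqrt{\log d})$. Klartag and Milman \cite{KM} proved that $3d$, and even $(2+\eps)d$, Steiner symmetrizations reach a ball up to a factor independent of $d$. At least $d-1$ steps are necessary in both cases. To our knowledge, the right leading constants have remained undetermined, between $1$ and $5$ in the first theorem and between $1$ and $2$ in the second.

We determine both. For $\lambda>1$, let $N_B(d,\lambda)$ be the least $n$ such that at most $n$ Minkowski symmetrizations place any convex body between $\lambda^{-1}$ and $\lambda$ times the centered ball of the same mean width. Define $N_S(d,\lambda)$ likewise, with Steiner symmetrizations and the ball of the same volume. Our first result (Theorems \ref{thm:two} and \ref{thm:lower}) is that
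$$
\lim_{\lambda\downarrow1}\ \lim_{d\to\infty}\frac{N_B(d,\lambda)}{d}=2 .
$$
Our second result (Theorems \ref{thm:isoM} and \ref{thm:isoS}) is that
$$
\lim_{\lambda\to\infty}\ \lim_{d\to\infty}\frac{N_B(d,\lambda)}{d}
=\lim_{\lambda\to\infty}\ \lim_{d\to\infty}\frac{N_S(d,\lambda)}{d}=1 .
$$
Each inner limit may be read as an upper or as a lower limit.

Our estimates can be compared with the mechanism of \cite{CD,K04}. On support functions, $B_u$ is an orthogonal projection, and for a random $u$ it contracts the nonconstant part by a factor $\frac{d-1}{d}$ in mean square. The worst case is that of linear functions, where $B_u$ removes one dimension out of $d$. Both sides of this fact have analogues here. For the upper bounds, we prove a contraction in the uniform norm for a whole random basis, with a factor of order $\log d/\sqrt d$. For the lower bound, we count the removed dimensions along an arbitrary list of directions, once forwards and once backwards. The two counts must involve essentially different directions, and this is the origin of the constant $2$.

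Section \ref{sec:def} fixes the notation. Sections \ref{sec:random} and \ref{sec:opt} prove the two halves of the first result. Sections \ref{sec:isoM} and \ref{sec:isoS} prove the second one, for Minkowski and then for Steiner. Section \ref{sec:open} lists what is left open, and the Appendix states the published theorems we use.

\section{Steiner and Minkowski symmetrizations}
\label{sec:def}

Let $d\geq2$ and let $D$ be the unit ball. For a linear subspace $E$, we write $P_E$ for the orthogonal projection onto $E$ and $D_E=D\cap E$. The volume of a convex set in its own dimension is $|\cdot|$. To a convex body $A$ we attach its support function $f_A(x)=\max_{a\in A}\langle a,x\rangle$ and three radii:
\begin{itemize}
\item the \textit{mean radius} $L(A)$, the average of $f_A$ on the unit sphere;
\item the \textit{circumradius} $R(A)=\max_{a\in A}|a|$;
\item the \textit{volume radius} $r(A)$, defined by $|r(A)D|=|A|$.
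\end{itemize}
The function $f_A$ is $R(A)$-Lipschitz, and the Hausdorff distance is $d_H(A,A')=\max_{|x|=1}|f_A(x)-f_{A'}(x)|$. Symmetric bodies and ellipsoids are centered at the origin. The letters $c,C$ denote positive absolute constants, which may change from line to line.

For a unit vector $u$, let $\pi_u$ be the reflection in $u^\perp$, so that $B_uA=\frac12(A+\pi_uA)$. For a list $\bu=(u_1,\dots,u_n)$, set $B_\bu=B_{u_n}\circ\dots\circ B_{u_1}$, and define $S_\bu$ in the same way. Let $Q_i=u_iu_i^T$, $P_i=\Id-Q_i$, and let $\xi_1,\xi_2,\dots$ be independent uniform signs. Since $f_{B_uA}=\frac12(f_A+f_A\circ\pi_u)$,
\begin{equation}
\label{eq:rep}
f_{B_\bu A}(x)=\E_\xi f_A(Ox),\qquad O=(P_1+\xi_1Q_1)\c dots(P_n+\xi_nQ_n).
\end{equation}
The random matrix $O$ is orthogonal. The following facts are classical (see \cite{S}).

\begin{lem}
\label{lem:basic}
\begin{itemize}
\item[$(i)$] Both operations preserve inclusions and central symmetry, commute with dilations and fix the centered balls. Moreover $L(B_uA)=L(A)$, $|S_uA|=|A|$, $S_uA\subset B_uA$, and $S_u$ maps ellipsoids to ellipsoids.
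\item[$(ii)$] Translating $A$ by $z$ translates $B_uA$ and $S_uA$ by $P_{u^\perp}z$.
\item[$(iii)$] If $u\in E$, both operations preserve $P_{E^\perp}A$. Moreover $P_EB_uA=B_uP_EA$ and $(S_uA)\cap E=S_u(A\cap E)$.
\item[$(iv)$] If $u\perp v$ and $\pi_vA=A$, then $B_uA$ and $S_uA$ are invariant under $\pi_v$.
\end{itemize}
\end{lem}

\begin{defi}
A list is \textbf{complete in $E$} if all its directions lie in $E$ and the last $\dim E$ of them form an orthonormal basis of $E$.
\end{defi}

By Lemma \ref{lem:basic}, the symmetrals along such a list are invariant under $\Id-2P_E$, and they do not change when $A$ is translated along $E$.

\begin{rem}
\label{rem:trivial}
For every $\lambda$, both $N_B(d,\lambda)$ and $N_S(d,\lambda)$ are at least $d-1$. Indeed, let $A=[-e,e]+\eta D$ with $|e|=1$. Given at most $d-2$ directions, some unit vector $x$ is orthogonal to them and to $e$. Both symmetrals have width $2\eta$ in the direction $x$, while $L(A)/\eta$ and $r(A)/\eta$ tend to infinity as $\eta\to0$.
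\end{rem}

\section{Random Minkowski symmetrizations}
\label{sec:random}

A \textit{random basis} $U=(U_1,\dots,U_d)$ is the list of columns of a Haar distributed orthogonal matrix.

\subsection{Two bases suffice}

\begin{thm}
\label{thm:two}
Let $A$ be a convex body and let $U,V$ be independent random bases. With probability at least $1-2d^{-2}$,
$$
d_H\big(B_VB_UA,\,L(A)D\big)\leq C\,\frac{\log^2d}{\sqrt d}\,L(A).
$$
\end{thm}

\begin{rem}
Symmetrizing along orthonormal bases is Klartag's idea \cite{K02,K04}. Compared with \cite{K02}, Theorem \ref{thm:two} uses $2d$ steps instead of $5d$, and its error is polynomially small in $d$.
\end{rem}

The theorem follows from a contraction estimate, applied twice.

\begin{prop}
\label{prop:contr}
With probability at least $1-d^{-2}$,
$$
d_H\big(B_UA,\,L(A)D\big)\leq C\,\frac{\log d}{\sqrt d}\,R(A).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:two}]
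Translations of $A$ do not affect $B_UA$, so we may assume $0\in A$. Then $A$ contains a segment of length $R(A)$, which gives $R(A)\leq C\sqrt d\,L(A)$. By Proposition \ref{prop:contr}, $R(B_UA)\leq CL(A)\log d$ with probability at least $1-d^{-2}$. Apply the proposition again, conditionally on $U$, to $B_UA$, whose mean radius is $L(A)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:contr}}

We use the usual dyadic grouping of coordinates by size. Let $m=\lfloor\log_2d\rfloor+1$, $s_0=0$, $s_k=2^{k-1}$ for $1\leq k<m$, and $s_m=d$. Note that $s_{m-1}\leq d/2$. Let $\Gamma=D\cap d^{-1}\mathbb Z^d$.

Given $x\in\Gamma$, order the indices by decreasing $|x_i|$, breaking ties by index. Let $J_k$ consist of the first $s_k$ indices, and for $1\leq k\leq m$ put $t_k=\max_{i\notin J_{k-1}}|x_i|$. The \textit{$k$-th record} of $x$ is the ordered list of pairs $(i,x_i)$, $i\in J_k$, together with $|x|$. It determines $t_k$ and all earlier records.

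\begin{lem}
\label{lem:records}
There are at most $d^{7s_k}$ different $k$-th records, and $\sum_{k=1}^m s_kt_k^2\leq9$ for every $x\in\Gamma$.
\end{lem}

\begin{proof}
Each pair takes at most $d(2d+1)\leq d^4$ values, and $|x|$ takes at most $d^2+1\leq d^3$. Next, $s_1t_1^2\leq1$. For $k\geq2$ we have $s_k\leq8(s_{k-1}-s_{k-2})$, so $s_kt_k^2\leq8\sum_{i\in J_{k-1}\setminus J_{k-2}}x_i^2$.
\end{proof}

Write $R=R(A)$ and $L=L(A)$. By (\ref{eq:rep}), the support function of $B_UA$ at $\sum x_iU_i$ is
\begin{equation}
\label{eq:F}
F(x)=\E_\xi f_A\Big(\sum_i\xi_ix_iU_i\Big).
\end{equation}
Fix $x\in\Gamma$ and let $Z_k=\E[F(x)\mid U_i,\ i\in J_k]$, so that $Z_0=L|x|$ and $Z_m=F(x)$. Given the signs and $(U_i)_{i\in J_k}$, the vector $\sum_{i\notin J_k}\xi_ix_iU_i$ is uniform on a sphere in the orthogonal complement of these columns. The radius of this sphere is determined by the $k$-th record. Hence the random variable $Z_k-Z_{k-1}$ depends on $x$ only through that record.

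Now condition on $(U_i)_{i\in J_{k-1}}$. The other columns form a random basis of a space of dimension at least $d/2$. If they are replaced by vectors $U_i'$, then $F(x)$ changes by at most
$$
R\,\E_\xi\Big|\sum_{i\notin J_{k-1}}\xi_ix_i(U_i-U_i')\Big|
\leq R\,t_k\Big(\sum_{i\notin J_{k-1}}|U_i-U_i'|^2\Big)^{1/2}.
$$
The factor $t_k$, gained by averaging over the signs, is the essential point. Since $F(x)$ is unchanged when a column changes sign, (A1) applies although the orthogonal group is disconnected. With Jensen's inequality, it gives
$$
\E e^{\theta(Z_k-Z_{k-1})}\leq\E e^{\theta(F(x)-Z_{k-1})}\leq e^{C\theta^2R^2t_k^2/d},\qquad\theta\in\R .
$$
Therefore $|Z_k-Z_{k-1}|\leq CRt_k\sqrt{s_k(\log d)/d}$, except with probability $2d^{-11s_k}$. By Lemma \ref{lem:records}, this holds for all $k$ and all $x\in\Gamma$, except with probability $2\sum_kd^{-4s_k}\leq d^{-2}$. On that event, the Cauchy--Schwarz inequality yields
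$$
\big|F(x)-L|x|\big|\leq CR\sqrt{\frac{\log d}{d}}\ \sum_{k=1}^m t_k\sqrt{s_k}\leq CR\,\frac{\log d}{\sqrt d},\qquad x\in\Gamma .
$$
Finally, each unit vector lies within $d^{-1/2}$ of $\Gamma$, and $x\mapsto F(x)-L|x|$ is $2R$-Lipschitz. \qed

\section{Theorem of optimality}
\label{sec:opt}

The constant $2$ cannot be lowered, even if the directions are adapted to the body and need not be orthogonal.

\begin{thm}
\label{thm:lower}
Let $0<\eps\leq1$, $s=\lceil1024/\eps^2\rceil$ and $\delta=2^{-s}$. For $d\geq d_0(\eps)$, there is a symmetric convex body $A\supset D$ with $L(A)\leq1+2/d$ such that
$$
R(B_\bu A)\geq1+\delta
$$
for every list $\bu$ of at most $(2-\eps)d$ directions.
\end{thm}

Together with Theorem \ref{thm:two}, this proves our first result. The body is a ball with random spikes, in the spirit of Gluskin's polytopes \cite{Gl} and of Nasz\'odi's example \cite{N}.

\begin{lem}
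\label{lem:spikes}
Let $d$ be large and $M=d^3$. There are $v_1,\dots,v_M\in\R^d$ such that:
\begin{itemize}
\item[$(i)$] the body $A=\mathrm{conv}(D\cup\{\pm v_1,\dots,\pm v_M\})$ satisfies $L(A)\leq1+2/d$;
\item[$(ii)$] for every $a\in\R^d$, at least $M/\sqrt d$ indices $j$ satisfy $|\langle v_j,a\rangle|\geq|a|/4$.
\end{itemize}
\end{lem}

The next lemma counts the dimensions removed by the directions.

\begin{lem}
\label{lem:count}
In the notation of (\ref{eq:rep}), let
$$
T=P_1\cdots P_n,\qquad a_i=P_1\cdots P_{i-1}u_i,\qquad b_i=P_n\cdots P_{i+1}u_i .
$$
Then $\E_\xi O=T$, $\E_\xi[\xi_iO]=a_ib_i^T$, and
$$
\sum_{i=1}^na_ia_i^T=\Id-TT^T,\qquad\sum_{i=1}^nb_ib_i^T=\Id-T^TT .
$$
\end{lem}

\begin{rem}
Taking traces gives $\sum|a_i|^2=d-\|T\|_{HS}^2$. For independent uniform directions, this leads to $\E\|T\|_{HS}^2=d\,(\frac{d-1}{d})^n$, which is the contraction of \cite{CD} on spherical harmonics of degree one. Lemma \ref{lem:count} is a form of it valid for every list.
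\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $A$ be given by Lemma \ref{lem:spikes}. Suppose that $n\leq(2-\eps)d$ and $R(B_\bu A)<1+\delta$. Put $\chi(t)=(|t|-1)_+$. For $|y|\leq1$ we have $f_A(y)\geq|y|+\chi(\langle v_j,y\rangle)$. Since $O$ is orthogonal, (\ref{eq:rep}) implies
\begin{equation}
\label{eq:tail}
\E_\xi\,\chi(\langle v_j,Ox\rangle)\leq\delta\qquad\text{for all $j$ and all $x\in D$.}
\end{equation}

We first show that $T$ is small. For a unit vector $x$,
$$
\langle v_j,Tx\rangle=\E_\xi\langle v_j,Ox\rangle\leq f_{B_\bu A}(x)\leq2,
$$
so $|T^Tv_j|\leq2$. Applying Lemma \ref{lem:spikes} $(ii)$ to each column of $T$ gives
$$
\frac{M}{16\sqrt d}\,\|T\|_{HS}^2\leq\sum_j|T^Tv_j|^2\leq4M .
$$
Thus $\|T\|_{HS}^2\leq64\sqrt d$. By Lemma \ref{lem:count}, for large $d$,
$$
\sum_{i=1}^n\big(|a_i|^2+|b_i|^2-1\big)\geq2d-128\sqrt d-n\geq\tfrac34\eps d .
$$
Each term is at most $1$, and the terms smaller than $\eps/4$ contribute at most $\eps d/2$ in total. Hence the set $\mathcal I$ of indices whose term is at least $\eps/4$ has at least $\eps d/4$ elements. As $|a_i|,|b_i|\leq1$,
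$$
|a_i||b_i|^2\geq|a_i|^2|b_i|^2\geq|a_i|^2+|b_i|^2-1\geq\eps/4,\qquad i\in\mathcal I .
$$

By Lemma \ref{lem:spikes} $(ii)$ and double counting, one spike $v=v_j$ satisfies $|\langle v,a_i\rangle|\geq|a_i|/4$ for at least $\eps\sqrt d/4$ indices $i\in\mathcal I$. For large $d$, we can select a set $\mathcal J$ of exactly $s$ such indices. For $i\in\mathcal J$, the random variable $Y_i=\langle v,Ob_i\rangle$ satisfies
$$
\E_\xi|Y_i|\geq\big|\E_\xi[\xi_iY_i]\big|=|\langle v,a_i\rangle|\,|b_i|^2\geq\eps/16 .
$$
Let $(\eta_i)_{i\in\mathcal J}$ be uniform signs, independent of each other and of $\xi$. Since $\sum b_ib_i^T\leq\Id$, the vector $x=s^{-1/2}\sum_{\mathcal J}\eta_ib_i$ lies in $D$. We use in turn (\ref{eq:tail}), the symmetry of the $\eta_i$, and Jensen's inequality in $\xi$:
\begin{align*}
\delta&\geq\E_\eta\E_\xi\,\chi\Big(s^{-1/2}\sum_{\mathcal J}\eta_iY_i\Big)
=\E_\eta\E_\xi\,\chi\Big(s^{-1/2}\sum_{\mathcal J}\eta_i|Y_i|\Big)\\
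&\geq\E_\eta\,\chi\Big(s^{-1/2}\sum_{\mathcal J}\eta_i\,\E_\xi|Y_i|\Big)
\geq2^{1-s}\chi\big(\eps\sqrt s/16\big).
\end{align*}
The last step keeps only the event that all the $\eta_i$ are equal. Since $\eps\sqrt s/16\geq2$, we obtain $\delta\geq2\delta$, a contradiction.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{lem:spikes}]
Take $v_j=g_j/\sqrt{8\log d}$, with independent standard Gaussian vectors $g_j$. If $\gamma$ is a standard normal variable and $t\geq1$, then $\E\chi(\gamma/t)\leq e^{-t^2/2}$, where again $\chi(\cdot)=(|\cdot|-1)_+$. So $\E[L(A)-1]\leq Md^{-4}=1/d$. As $L(A)\geq1$, Markov's inequality gives $(i)$ with probability at least $1/2$.

For a fixed unit vector $a$, the event $|\langle v_j,a\rangle|\geq1/3$ has probability $d^{-4/9+o(1)}\geq2d^{-1/2}$. By Hoeffding's inequality, it occurs for at least $M/\sqrt d$ indices, except with probability $e^{-2d^2}$. The sphere has a $(1/d)$-net with at most $(3d)^d$ points. Hence, with probability tending to $1$, this holds at every point of the net, and also $\max_j|v_j|\leq\sqrt d$. Then $(ii)$ follows, since $1/3-d^{-1/2}\geq1/4$.
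\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
The two expectations are read off the expansion of the product $O$. With $T_0=\Id$ and $T_i=P_1\cdots P_i$, we have
$$
T_{i-1}T_{i-1}^T-T_iT_i^T=T_{i-1}Q_iT_{i-1}^T=a_ia_i^T .
$$
Summing over $i$ gives the first identity. Reversing the list gives the second.
\end{proof}

\section{Isomorphic Minkowski symmetrizations}
\label{sec:isoM}

We now accept an error factor which is bounded independently of $d$. This halves the number of steps.

\subsection{One basis and a few more directions}

\begin{thm}
\label{thm:isoM}
Let $0<\eps\leq1$ and $d\geq d_0(\eps)$. For every convex body $A$ of $\R^d$, there is a list $\bu$ of at most $(1+\eps)d$ directions such that
$$
c\sqrt\eps\,L(A)D\subset B_\bu A\subset C\,L(A)D .
$$
\end{thm}

We need to replace $\log d$ by $\sqrt{\log d}$ in Proposition \ref{prop:contr}, at the cost of a constant factor.

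\begin{prop}
\label{prop:sharp}
For a random basis $U$,
$$
\E R(B_UA)\leq C\Big(L(A)+R(A)\sqrt{(\log d)/d}\Big).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:isoM}]
Assume $L(A)=1$ and set $k=\lfloor\eps d/2\rfloor$. By (A2), $A$ is covered by at most $\sqrt d$ balls of radius $C\sqrt{d/\log d}$. By averaging, there is a subspace $E_0$ of dimension $\lceil k/2\rceil$ on whose unit sphere $f_A$ has mean at least $1$. For large $d$, some $k$-dimensional subspace $E$ contains $E_0$ and the centers of the balls. Then $R(P_{E^\perp}A)\leq C\sqrt{d/\log d}$.

Let $g$ be a standard Gaussian vector and let $\rho$ be the mean radius of $P_EA$ within $E$. Jensen's inequality gives
$$
\E f_A(P_{E_0}g)\leq\E f_A(P_Eg)\leq\E f_A(g).
$$
The mean norm of a standard Gaussian vector of $\R^p$ lies between $\sqrt{p/2}$ and $\sqrt p$. Hence $1/2\leq\rho\leq\sqrt{2d/k}$.

Theorem \ref{thm:two}, applied in $E$, provides $2k$ directions, complete in $E$, which turn $A$ into a body $A'$ with $\frac\rho2D_E\subset P_EA'\subset2\rho D_E$. The projection onto $E^\perp$ is unchanged, so $R(A')\leq C\sqrt{d/\log d}$ for $d\geq d_0(\eps)$. By Proposition \ref{prop:sharp}, $R(B_UA')\leq C$ with probability at least $1/2$.

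For the other inclusion, $A'$ is invariant under $\Id-2P_E$, so $A'-A'\supset2P_EA'\supset\rho D_E$. This means that $f_{A'}(y)+f_{A'}(-y)\geq\rho|P_Ey|$. By (A1), with probability tending to $1$, $|P_EU_i|^2\geq k/(2d)$ for every $i$. In that case, (\ref{eq:F}) and Khintchine's inequality in Euclidean space give, for $|x|=1$,
$$
f_{B_UA'}\Big(\sum_ix_iU_i\Big)\geq\frac\rho2\,\E_\xi\Big|\sum_i\xi_ix_iP_EU_i\Big|
\geq c\Big(\sum_ix_i^2|P_EU_i|^2\Big)^{1/2}\geq c\sqrt\eps .
$$
Some basis satisfies both estimates, and $2k+d$ directions have been used.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}

Write $f=f_A$ and $R=R(A)$. For a matrix $G$ with columns $g_1,\dots,g_d$, put
$$
\Phi_G(x)=\E_\xi f\Big(\sum_i\xi_ix_ig_i\Big),\qquad\Psi(G)=\max_{x\in D}\Phi_G(x).
$$
Then $\Psi$ is convex and positively homogeneous, and $\Psi(U)=R(B_UA)$. Let $G$ have independent standard Gaussian entries. By (A3) and Jensen's inequality, $\E\Psi(G)\geq c\sqrt d\,\E\Psi(U)$. With $\ell=\E f(g_1)\leq\sqrt d\,L(A)$, it therefore suffices to prove
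\begin{equation}
\label{eq:gauss}
\E\Psi(G)\leq C\big(\ell+R\sqrt{\log d}\big).
\end{equation}
The function $\Phi_G$ is sublinear and even in each coordinate, hence nondecreasing in each $|x_i|$. Every $x\in D$ satisfies $|x_i|\leq x_i'+1/d$ for some $x'\in\Gamma$, and $(1/d,\dots,1/d)\in\Gamma$. So $\Psi(G)\leq2\max_\Gamma\Phi_G$.

Let $\mu=R/\sqrt{\log d}$ and consider the Moreau envelope
$$
\varphi(y)=\inf_z\big\{f(y-z)+\tfrac\mu2|z|^2\big\}.
$$
It is convex, its gradient is $\mu$-Lipschitz, and $f-R^2/(2\mu)\leq\varphi\leq f$. Let $g_i'$ be independent copies of the $g_i$, and let $\E'$ be the expectation over $\xi$ and $g'$ only. For $x\in\Gamma$, with the blocks of Lemma \ref{lem:records}, set
$$
Z_k=\E'\varphi\Big(\sum_{i\in J_k}\xi_ix_ig_i+2\sum_{i\notin J_k}x_ig_i'\Big).
$$
Then $Z_0\leq2\ell$ and $\Phi_G(x)\leq Z_m+R^2/(2\mu)$. Also, $Z_k-Z_{k-1}$ depends on $x$ only through its $k$-th record.

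Fix $k$, put $I=J_k\setminus J_{k-1}$, and condition on $(g_i)_{i\in J_{k-1}}$. For $y\in\R^d$ and $w=(w_i)_{i\in I}\in(\R^d)^I$, define
$$
\psi(y)=\E'\varphi\Big(\sum_{i\in J_{k-1}}\xi_ix_ig_i+y+2\sum_{i\notin J_k}x_ig_i'\Big),\qquad
q(w)=\E_\xi\psi\Big(\sum_{i\in I}\xi_ix_iw_i\Big)-\psi(0).
$$
Then $Z_k-Z_{k-1}=q(g_I)-\E'q(2g_I')$. The function $q$ is convex and nonnegative, with $q(0)=0$. In particular $q(2w)\geq2q(w)$. Since $\nabla\psi$ is $\mu$-Lipschitz and the signs are orthonormal,
$$
0\leq q(w+h)\leq q(w)+\langle\nabla q(w),h\rangle+\tfrac12\mu t_k^2|h|^2 .
$$
Minimizing in $h$ gives $|\nabla q|^2\leq2\mu t_k^2q$, so $\sqrt q$ is Lipschitz with constant $t_k\sqrt{\mu/2}$. By (A1), except with probability $e^{-\tau}$,
$$
q(g_I)\leq\Big(\E'\sqrt{q(g_I')}+t_k\sqrt{\mu\tau}\Big)^2\leq\E'q(2g_I')+2\mu t_k^2\tau .
$$
Take $\tau=s_k(7\log d+\theta)$ with $\theta\geq1$, and use a union bound over $k$ and the records. By Lemma \ref{lem:records}, except with probability $2e^{-\theta}$,
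$$
\max_\Gamma\Phi_G\leq2\ell+\frac{R^2}{2\mu}+18\mu(7\log d+\theta).
$$
Integrating in $\theta$ proves (\ref{eq:gauss}). \qed

\section{Isomorphic Steiner symmetrizations}
\label{sec:isoS}

\begin{thm}
\label{thm:isoS}
For $0<\eps\leq1$, there is $\Lambda=\Lambda(\eps)$ with the following property. If $d\geq d_0(\eps)$ and $A$ is a convex body of $\R^d$, then some list $\bu$ of at most $(1+\eps)d$ directions satisfies
$$
\Lambda^{-1}r(A)D\subset S_\bu A\subset\Lambda\,r(A)D .
$$
\end{thm}

Theorems \ref{thm:isoM} and \ref{thm:isoS}, with Remark \ref{rem:trivial}, prove our second result.

\begin{rem}
Klartag and Milman \cite{KM} reach an ellipsoid, up to a bounded factor, in $(1+\eps)d$ steps, and then spend $d-1$ further steps to round it. Our use of Milman's ellipsoid and of the volume ratio theorem follows their method, and we apply their theorem in small subspaces. The new point is Proposition \ref{prop:both}, which lets one basis do both jobs.
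\end{rem}

Throughout this section, $k=\lfloor\eps d/22\rfloor$ and $d\geq d_0(\eps)$.

\begin{prop}
\label{prop:inner}
Let $A$ have its centroid at the origin. Then $4k$ Steiner symmetrizations turn $A$ into a body containing an ellipsoid $\cE$ with $r(\cE)\geq c_\eps r(A)$, where $c_\eps>0$ depends only on $\eps$.
\end{prop}

\begin{prop}
\label{prop:both}
Let $K$ be a symmetric convex body containing an ellipsoid $\cE$, with $r(\cE)=1$ and $r(K)\leq v$. There is a list $\bu$ of at most $d+18k$ directions such that $S_\bu\cE=D$ and $S_\bu K\subset\Lambda(v,\eps)D$. For some subspace $G$, this list ends with an orthonormal basis of $G$ followed by a list complete in $G^\perp$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:isoS}]
Suppose first that the centroid of $A$ is the origin. Proposition \ref{prop:inner} gives a symmetral $A'\supset\cE$. The body $K=A'-A'$ contains $A'$, and $r(K)\leq4r(A)$ by (A4). After a dilation, Proposition \ref{prop:both} applies to $\cE\subset K$ with $v=4/c_\eps$. The resulting symmetral of $A'$ lies between $r(\cE)D$ and $\Lambda(v,\eps)r(\cE)D$, and $c_\eps r(A)\leq r(\cE)\leq r(A)$. At most $d+22k$ directions have been used.

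By Lemma \ref{lem:basic} $(ii)$, the end of the list erases any translation of $A$. So the assumption on the centroid is harmless.
\end{proof}

\subsection{Symmetrizing in a subspace}

For ellipsoids $X\subset E$ and $Y\subset E^\perp$, let $X\boxplus Y$ be the ellipsoid with gauge $(\|x\|_X^2+\|y\|_Y^2)^{1/2}$.

Let $\bu$ be complete in $E$ and let $K$ be symmetric. Then $S_\bu K$ is invariant under both maps $\pm(\Id-2P_E)$. Its projections onto $E$ and $E^\perp$ are therefore equal to its sections, and Lemma \ref{lem:basic} $(iii)$ gives
\begin{equation}
\label{eq:split}
P_ES_\bu K=S_\bu K\cap E=S_\bu(K\cap E),\qquad S_\bu K\cap E^\perp=P_{E^\perp}K .
\end{equation}
For an ellipsoid, this reads $S_\bu\cE=S_\bu(\cE\cap E)\boxplus P_{E^\perp}\cE$.

As in \cite{KM}, an ellipsoid of $E$ is turned into a ball by some orthonormal basis of $E$. Indeed, if $\rho$ is its volume radius, choose $u_1$ with $\rho u_1$ on its boundary. The symmetral is $[-\rho u_1,\rho u_1]\boxplus Y$, where $Y$ has volume radius $\rho$, and we continue in $E\cap u_1^\perp$.

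If $\cE\subset K$ and $|K|\leq v^d|\cE|$, then (A4) gives, for every subspace $E$,
\begin{equation}
\label{eq:ratio}
\frac{|K\cap E|}{|\cE\cap E|}\cdot\frac{|P_{E^\perp}K|}{|P_{E^\perp}\cE|}\leq(2v)^d .
\end{equation}
Both factors are at least $1$, so each is at most $(2v)^d$.

\begin{lem}
\label{lem:small}
Let $\cE\subset K$ be as in (\ref{eq:ratio}), let $\dim E=p\geq2$, and let $\rho$ be the volume radius of $\cE\cap E$ in $E$. Some list $\bu$ of at most $5p$ directions, complete in $E$, satisfies
$$
S_\bu\cE=\rho D_E\boxplus P_{E^\perp}\cE,\qquad P_ES_\bu K\subset C(2v)^{d/p}\rho D_E .
$$
\end{lem}

\begin{proof}
Use $p$ directions to turn $\cE\cap E$ into $\rho D_E$. The symmetral of $K\cap E$ has volume radius at most $(2v)^{d/p}\rho$, by (\ref{eq:ratio}). Apply (A7) to it, which takes $3p$ directions of $E$. Append any orthonormal basis of $E$, and use (\ref{eq:split}).
\end{proof}

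\subsection{Proof of Proposition \ref{prop:inner}}

Let $\mathcal M$ be the ellipsoid given by (A5) for $A\cap(-A)$, and put $W=A\cap(-A)\cap\mathcal M$. Then $|W|\geq c^d|\mathcal M|$ and, by (A4), $|W|\geq c^d|A|$. The polar bodies satisfy $\mathcal M^\circ\subset W^\circ$, and $|W^\circ|\leq C^d|\mathcal M^\circ|$ by the Blaschke--Santal\'o inequality. By (A6), there is a subspace $H$ of codimension $k$ with $W^\circ\cap H\subset\Lambda_0\mathcal M^\circ$, where $\Lambda_0$ depends only on $\eps$. Taking polars in $H$,
$$
P_HW\supset Y:=\Lambda_0^{-1}P_H\mathcal M .
$$
Let $E=H^\perp$. Apply (A7) to $W\cap E$ and append an orthonormal basis of $E$. We get a list $\bu$ of $4k$ directions such that $S_\bu(W\cap E)$ contains a centered ball $X$ of $E$ with $|X|\geq c^k|W\cap E|$. By (\ref{eq:split}),
$$
S_\bu A\supset S_\bu W\supset\mathrm{conv}(X\cup Y)\supset\cE:=2^{-1/2}(X\boxplus Y).
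$$
Using (A4) twice, and $\mathcal M\supset W$,
$$
|\cE|\geq c^d|X|\,|Y|\geq(c/\Lambda_0)^d\,|W\cap E|\,|P_HW|\geq(c/\Lambda_0)^d|W| .
$$
Since $|W|\geq c^d|A|$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:both}}

The aim is to find a large subspace $G$ on which the body is comparable to the ellipsoid, and on which the ellipsoid has volume radius exactly $1$. The extreme axes of $\cE$ will serve to adjust this volume. The constants $\Lambda_i$ depend only on $v$ and $\eps$.

\medskip\noindent\textit{Step 1: the extreme axes.}
Let $e^{\alpha_1}\geq\dots\geq e^{\alpha_d}$ be the semi-axes of $\cE$, so that $\sum\alpha_i=0$. Let $E_+$ and $E_-$ be spanned by the first $k$ and the last $k$ principal directions. Let $\sigma_+\geq0$ and $\sigma_-\leq0$ be the corresponding sums of the $\alpha_i$, and let $H=(E_+\oplus E_-)^\perp$.

Apply Lemma \ref{lem:small} in $E_+$ and then in $E_-$. The second list does not change projections onto $E_+$. After at most $10k$ steps, we get bodies $\cE_1\subset K_1$ with
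$$
\cE_1=e^{\sigma_+/k}D_{E_+}\boxplus e^{\sigma_-/k}D_{E_-}\boxplus(\cE\cap H),\qquad P_{E_\pm}K_1\subset\Lambda_1\cE_1 .
$$

\medskip\noindent\textit{Step 2: a large bounded section.}
Put $k'=\lfloor k^2/d\rfloor$, so that $c\eps^2d\leq k'\leq k$. By (\ref{eq:ratio}), $|P_HK_1|\leq(2v)^d|\cE\cap H|$, and $\dim H\geq d/2$. By (A6), there is $G_0\subset H$, of codimension $k'$ in $H$, with $P_HK_1\cap G_0\subset\Lambda_2\cE_1$. Decomposing a point along $E_+$, $E_-$ and $H$, we obtain
\begin{equation}
\label{eq:bounded}
K_1\cap(E_+\oplus E_-\oplus G_0)\subset\Lambda_3\cE_1,\qquad\Lambda_3=2\Lambda_1+\Lambda_2 .
\end{equation}

\medskip\noindent\textit{Step 3: balancing the volume.}
For a subspace $F$, let $\omega(F)=\log(|\cE_1\cap F|/|D_F|)$. Then $\omega(E_\pm)=\sigma_\pm$ and $\omega(H)=-\sigma_+-\sigma_-$. By Cauchy's interlacing theorem, $\beta=\omega(H)-\omega(G_0)$ satisfies
$$
k'\alpha_{d-k}\leq\beta\leq k'\alpha_{k+1}.
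$$
The first $d-k$ numbers $\alpha_i$ have mean at most $\sigma_+/k$, and the others are at most $\alpha_{d-k}$. Hence $0\leq d\sigma_+/k+k\alpha_{d-k}$. As $k'\leq k^2/d$ and $\sigma_+\geq0$, this gives $k'\alpha_{d-k}\geq-\sigma_+$. Symmetrically, $k'\alpha_{k+1}\leq-\sigma_-$. So
$$
-\sigma_+\leq\beta\leq-\sigma_- .
$$
For a $k$-dimensional subspace $F$ of $E_+\oplus E_-$, we have
$$
\omega(F\oplus G_0)=\omega(F)-\sigma_+-\sigma_--\beta .
$$
This is nonnegative for $F=E_+$ and nonpositive for $F=E_-$. The Grassmannian being connected, it vanishes for some $F$. We set $G=F\oplus G_0$, which has codimension $k+k'$.

\medskip\noindent\textit{Step 4: rounding.}
Since $\omega(G)=0$, some orthonormal basis of $G$ turns $\cE_1\cap G$ into $D_G$. Let $\cE_2\subset K_2$ be the resulting bodies. By (\ref{eq:split}) and (\ref{eq:bounded}),
$$
\cE_2=D_G\boxplus P_{G^\perp}\cE_1,\qquad P_GK_2\subset\Lambda_3D_G .
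$$
As $|\cE_2|=|D|$, the section $\cE_2\cap G^\perp$ has volume radius $1$. Apply Lemma \ref{lem:small} in $G^\perp$. The ellipsoid becomes $D$. The projection of the body onto $G^\perp$ falls into $\Lambda_4D$, and its projection onto $G$ does not change. So the body ends inside $(\Lambda_3+\Lambda_4)D$. The number of directions is at most
$$
10k+(d-k-k')+5(k+k')\leq d+18k,
$$
as required. \qed

\section{Open questions}
\label{sec:open}

Our results describe $N_B(d,\lambda)/d$ at the two ends of the range of $\lambda$. Does this ratio converge for each fixed $\lambda$, and how does the limit pass from $2$ to $1$?

Theorems \ref{thm:isoM} and \ref{thm:isoS} lose a factor depending on $\eps$. Is a single well chosen orthonormal basis enough to come within an absolute factor of a ball?

We have not determined the analogue of our first result for Steiner symmetrization. The inclusion $S_uA\subset B_uA$ bounds Steiner symmetrals only from outside, so it does not transfer Theorem \ref{thm:lower}. What is the optimal constant for $N_S(d,\lambda)$ as $\lambda\downarrow1$?

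\appendix
\section{Appendix: results used in the proofs}

Unless another source is given, these statements can be found in \cite{AGM}.

\begin{itemize}
\item[(A1)] \textit{Concentration.} If $V$ is Haar distributed on $SO(p)$ and $\phi$ is $b$-Lipschitz for the Hilbert--Schmidt norm, then $\E e^{\theta(\phi(V)-\E\phi(V))}\leq e^{C\theta^2b^2/p}$ for all real $\theta$ (see also \cite{Me}). If $g$ is a standard Gaussian vector and $\phi$ is $b$-Lipschitz, then $\phi(g)\leq\E\phi(g)+b\sqrt{2\tau}$ with probability at least $1-e^{-\tau}$.

\item[(A2)] \textit{Sudakov's inequality.} For $t>0$, a convex body $A$ of $\R^d$ is covered by at most $\exp(CdL(A)^2/t^2)$ balls of radius $t$.

\item[(A3)] \textit{Polar decomposition} \cite{MaP}. A $d\times d$ standard Gaussian matrix can be written $G=UW$, where $U$ is Haar distributed on $O(d)$ and independent of $W=(G^TG)^{1/2}$. Moreover $\E W=\kappa\,\Id$ with $\kappa\geq c\sqrt d$.

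\item[(A4)] \textit{Volume inequalities.} For a symmetric convex body $K$ and a subspace $E$,
$$
|K|\leq|K\cap E|\,|P_{E^\perp}K|\leq2^d|K|,\qquad|K|\,|K^\circ|\leq|D|^2
$$
(Rogers--Shephard and Blaschke--Santal\'o). For any convex body, $|A-A|\leq4^d|A|$ (Rogers--Shephard). If its centroid is the origin, $|A\cap(-A)|\geq2^{-d}|A|$ \cite{MP}.

\item[(A5)] \textit{Milman's ellipsoid.} For every symmetric convex body $K$ of $\R^d$, there is an ellipsoid $\mathcal M$ with $|\mathcal M|=|K|$ and $|K\cap\mathcal M|\geq c^d|K|$.

\item[(A6)] \textit{Volume ratio theorem} (Szarek and Tomczak-Jaegermann). Let a symmetric convex body $K$ of $\R^p$ contain an ellipsoid $\cE$, with $|K|\leq v^p|\cE|$. For $1\leq j<p$, there is a subspace $G$ of codimension $j$ such that $K\cap G\subset(Cv)^{p/j}\cE$.

\item[(A7)] \textit{The Klartag--Milman theorem} \cite{KM}. For $p\geq2$, every convex body $K$ of $\R^p$ is turned by $3p$ Steiner symmetrizations into a body lying between the centered balls of radii $c\,r(K)$ and $C\,r(K)$.
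\end{itemize}

\end{document}
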